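\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rn}{\mathbb{R}^N}
\newcommand{\sn}{\mathbb{S}^N}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\TB}{\mathbb{T}^2_b}
\newcommand{\KB}{\mathbb{K}^2_{b}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Es}{\mathbb{E}_s}
\newcommand{\Et}{\mathbb{E}_t}
\newcommand{\dd}{\mathrm d}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\jsn}{sn}
\DeclareMathOperator{\jcn}{cn}
\DeclareMathOperator{\jdn}{dn}
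\DeclareMathOperator{\spn}{span}

\begin{document}

\title{The Sharp Willmore Inequality for Klein Bottles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every branched conformal immersion of a Klein bottle into $\rn$ has Willmore energy at least $6\pi\EE(2\sqrt2/3)\approx6.682\pi$, with equality only for the M\"obius images of Lawson's bipolar surface $\tilde\tau_{3,1}$. This establishes the conjecture of Hirsch and M\"ader-Baumdicker in all conformal classes and all codimensions. The proof replaces the single M\"obius transformation in the conformal area method of Li--Yau by a family of M\"obius transformations that varies from one circle of the Klein bottle to the next.
\end{abstract}

\maketitle

\section{Introduction}

The Willmore energy of a closed surface $\psi:M\to\rn$ with mean curvature vector $H$ is
\[
\W(\psi)=\int_M|H|^2\,\dd M .
\]
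It is M\"obius invariant, and a basic problem is to find its minimum for each topological type. For tori, Willmore \cite{W} predicted the value $2\pi^2$. Li and Yau \cite{LY} and Montiel and Ros \cite{MR} obtained this bound in certain conformal classes by means of the conformal area. Marques and Neves \cite{MN} proved it in $\R^3$, and Ni and Wang \cite{NW2} recently proved it in every codimension. For projective planes the minimum is $6\pi$, attained by the Veronese surface \cite{LY}. Kusner \cite{K} conjectured that every closed surface other than the sphere and the projective plane has $\W>6\pi$. In $\mathbb S^4$, his conjecture is known for surfaces with nonzero normal Euler number, by work of Bernstein and Ketover \cite{BK} and of Carlotto, Li and Wang \cite{CLW}.

Among Klein bottles in $\rn$, $N\ge4$, a minimizer exists by Breuning, Hirsch and M\"ader-Baumdicker \cite{BHM}. The candidate is Lawson's bipolar minimal surface $\tilde\tau_{3,1}\subset\mathbb S^4$ \cite{L}, whose metric maximizes the normalized first eigenvalue of the Laplacian \cite{JNP,EGJ}. Its energy is\footnote{$\KK(\cdot)$ and $\EE(\cdot)$ are the complete elliptic integrals, written as functions of the modulus.}
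\[
\W_0:=6\pi\,\EE\Bigl(\frac{2\sqrt2}{3}\Bigr)\approx6.682\pi .
\]
The conformal classes of the Klein bottle are represented by flat Klein bottles $\KB$, $b>0$, and $\tilde\tau_{3,1}$ belongs to the class $b_0=\KK(1/2)/\pi\approx0.537$. Hirsch and M\"ader-Baumdicker \cite{HM} showed that $\tilde\tau_{3,1}$ is the unique minimizer in this class. They conjectured that it is the unique minimizer among all Klein bottles.

There has been recent progress on both conjectures. Ni and Wang \cite{NW1} proved $\W>6\pi$ for $0.350\lesssim b\lesssim0.755$, and $\W>\W_0$ for immersions with flat induced metric. In \cite{NW2} they announce a forthcoming proof of $\W>6\pi$ for all Klein bottles, which we have not seen. Wang and Xie \cite{WX} proved $\W>\W_0$ for linearly full minimal Klein bottles in $\sn$, $N\ge6$. To our knowledge, the bound $\W\ge\W_0$ has not been proved for all immersions in any conformal class other than $b_0$. We prove it in every class.

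\begin{theorem}\label{thm-main}
Let $b>0$, and let $\psi$ be a branched conformal immersion of $\KB$ into $\rn$ or $\sn$. Then
\[
\W(\psi)\ \ge\ 6\pi\,\EE\Bigl(\frac{2\sqrt2}{3}\Bigr).
\]
Equality holds if and only if $b=b_0$ and $\psi$ is M\"obius congruent to $\tilde\tau_{3,1}$.
\end{theorem}

Every immersion is conformal for its induced metric, and the energy of a minimal surface in $\sn$ is its area. Hence we have the following corollary.

\begin{corollary}
The Hirsch--M\"ader-Baumdicker conjecture is true. In particular, Kusner's conjecture holds for all Klein bottles, and every branched minimal Klein bottle in $\sn$ has area at least $\W_0$.
\end{corollary}

We make no claim about Kusner's conjecture for surfaces of negative Euler characteristic.

We now describe the proof. The method of Li and Yau bounds $\W$ from below by the area of one M\"obius image of the surface, and so discards the mean curvature of that image. Up to rotations, a M\"obius transformation of $\sn$ is a point $Z$ of hyperbolic space. We let $Z$ move over the surface. This gives a lower bound for $\W$ that recovers part of the discarded term and still involves only first derivatives (Proposition \ref{prop-gauge}).

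When $b\ge b_0$, we cut $\KB$ into two M\"obius bands and a cylinder. On the cylinder, $Z$ follows the conformal barycentres of the parallel circles. The cylinder then contributes a nonnegative amount, and each band contributes at least $\W_0/2$. When $b<b_0$, we use the perpendicular family of circles, and $Z$ runs along a closed curve lying between a fixed point and their barycentres. The problem then reduces to Wirtinger's inequality and the positivity of an explicit polynomial.

Several ingredients come from earlier work. Balancing is due to Hersch \cite{H} and Li--Yau \cite{LY}, and the conformal barycentre to Douady and Earle \cite{DE}. Using conformality to weight the two partial derivatives unequally goes back to Montiel and Ros \cite{MR}. The idea of studying the curve of averages over parallel circles is taken from Ni and Wang \cite{NW2}, who also point out that it applies to Klein bottles. They keep the M\"obius transformation fixed and control this curve through the Gauss map. None of their estimates is used here.

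\medskip
\noindent{\bf Plan of the paper.} Section \ref{sec2} fixes the notation and writes Lawson's surface in terms of Jacobi functions. Section \ref{sec3} derives the energy formula for a moving M\"obius transformation. Sections \ref{sec4} and \ref{sec5} treat $b\ge b_0$ and $b<b_0$, respectively. Two technical lemmas are proved in Appendix \ref{app}.

\section{Flat Klein bottles and Lawson's bipolar surface}\label{sec2}

\subsection{Flat Klein bottles}
As in \cite{NW1}, let $\TB=\R^2/(\Z\times b\Z)$ carry the metric $\dd x^2+\dd y^2$, and let $\KB$ be its quotient by
\[
(x,y)\longmapsto\bigl(x+\tfrac12,-y\bigr).
\]
Every conformal Klein bottle is equivalent to some $\KB$. We identify maps on $\KB$ with their lifts. The circles $y=\mathrm{const}$ are called \emph{horizontal}, and the circles $x=\mathrm{const}$ \emph{vertical}.

A branched conformal immersion is a smooth, weakly conformal map whose differential vanishes at only finitely many points. Stereographic projection preserves the energy, so from now on $\psi:\KB\to\sn\subset\R^{N+1}$. We denote by $H$ its mean curvature vector in $\sn$, so that
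\[
\W(\psi)=\int_{\KB}(1+|H|^2)\,\dd M .
\]
We may assume that this integral is finite.

We will use Wirtinger's inequality in the antiperiodic form
\begin{equation}\label{eq-wirt}
\int_0^l|\Gamma'|^2\ge\frac{\pi^2}{l^2}\int_0^l|\Gamma|^2\qquad\text{whenever }\Gamma(l)=-\Gamma(0).
\end{equation}

\subsection{Lawson's bipolar surface}
Let $\jsn,\jcn,\jdn$ be the Jacobi functions of modulus $1/2$ (see \cite[Chapter XXII]{WW}), and put
\[
\KK=\KK(1/2)=1.685750\ldots,\qquad \EE=\EE(1/2)=1.467462\ldots .
\]
Thus $\jcn^2=1-\jsn^2$ and $\jdn^2=1-\frac14\jsn^2$. The reflection $s\mapsto2\KK-s$ preserves $\jsn$ and $\jdn$, and changes the sign of $\jcn$. Set
\[
V=2\jdn^2-\tfrac34,\qquad L=-\frac{\dd^2}{\dd s^2}-V .
\]
The differential equations of the Jacobi functions read
\begin{equation}\label{eq-lame}
L\jdn=-\jdn,\qquad L\jcn=-\tfrac14\jcn,\qquad L\jsn=0 .
\end{equation}
Write $\Es$ for the average over $s\in\R/4\KK\Z$. Then $\Es\jdn^2=\EE/\KK$, and
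\[
\kappa:=\Es\jdn=\frac{\pi}{2\KK},\qquad \overline V:=\Es V=\frac{2\EE}{\KK}-\frac34 .
\]
We will need the numerical bounds
\begin{equation}\label{eq-num}
0.991<\overline V<0.9911,\qquad 0.8682<\kappa^2<0.8683,\qquad \frac{\kappa^2\KK}{\EE}>0.9974 .
\end{equation}

Consider the map
\begin{equation}\label{eq-Phi}
\Phi(t,s)=\Bigl(\sqrt{\tfrac58}\,\jsn s,\ \tfrac1{\sqrt2}\,e^{it/2}\jcn s,\ \tfrac1{\sqrt2}\,e^{it}\jdn s\Bigr)\in\R\oplus\mathbb C\oplus\mathbb C .
\end{equation}
One checks that $|\Phi|=1$, $|\Phi_t|^2=|\Phi_s|^2=V/2$, $\Phi_t\cdot\Phi_s=0$ and $\Delta\Phi=-V\Phi$. With $t=4\pi x$ and $s=\KK+4\pi y$, the map $\Phi$ is therefore a conformal minimal immersion of $\mathbb K^2_{b_0}$ into $\mathbb S^4$. By Landen's transformation, its energy is
\begin{equation}\label{eq-W0}
4\pi\KK\,\overline V=\pi(8\EE-3\KK)=\W_0 .
\end{equation}
We will show that the M\"obius images of $\Phi$ are the only Klein bottles of energy $\W_0$. Since $\tilde\tau_{3,1}$ has this energy \cite{JNP,HM}, it is one of them.

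\section{The Willmore energy in a moving M\"obius frame}\label{sec3}

Let $\langle\,,\rangle$ be the Lorentz product on $\R\oplus\R^{N+1}$, and let
\[
\HH=\{Z=(z_0,z)\mid\langle Z,Z\rangle=-1,\ z_0>0\}
\]
be hyperbolic space. On the tangent spaces $T_Z\HH=Z^\perp$ we write the metric with a dot. Put $X=(1,\psi)$, and for $Z\in\HH$ define
\begin{equation}\label{eq-Psi}
\rho=-\langle X,Z\rangle=z_0-z\cdot\psi>0,\qquad Y=X/\rho,\qquad \Psi=Y-Z .
\end{equation}
Then $\Psi$ is a unit vector in $T_Z\HH$. If $Z$ is constant, $\Psi$ is the composition of $\psi$ with a M\"obius transformation onto the unit sphere of $T_Z\HH$.

Now we let $Z$ vary. Let $(x_1,x_2)$ be either $(x,y)$ or $(y,x)$, up to a translation and a common constant factor, and write $\lambda=|\partial_1\psi|^2=|\partial_2\psi|^2$. Suppose that $Z:\KB\to\HH$ is continuous, piecewise smooth, and depends only on $x_1$. Let $\nabla$ be the covariant derivative along $Z$ in the direction $\partial_1$, and set
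\[
\zeta=\partial_1Z,\qquad \hat\zeta=\zeta-(\zeta\cdot\Psi)\Psi .
\]
Away from the branch points we decompose $z=(z\cdot\psi)\psi+z^\top+z^\perp$, where $z^\top$ is tangent to the surface and $z^\perp$ is normal to it in $\sn$.

\begin{proposition}\label{prop-gauge}
We have
\begin{equation}\label{eq-conf}
|\partial_2\Psi|^2=|\nabla\Psi+\hat\zeta|^2=\frac{\lambda}{\rho^2},\qquad \partial_2\Psi\cdot(\nabla\Psi+\hat\zeta)=0,
\end{equation}
and
\begin{equation}\label{eq-energy}
\W(\psi)=\int_{\KB}\Bigl(\frac{\lambda}{\rho^2}-\nabla\Psi\cdot\zeta-|\hat\zeta|^2\Bigr)\dd x_1\dd x_2+\RR,
\end{equation}
where
\[
\RR=\int_{\KB}\lambda\Bigl|H-\frac{z^\perp}{\rho}\Bigr|^2\dd x_1\dd x_2\ge0 .
\]
If $\RR=0$, then $\Delta Y\in\spn\{Y,\partial_1Y,\partial_2Y,Z\}$ wherever $\lambda>0$ and $Z$ is smooth.
\end{proposition}

\begin{proof}
Since $\partial_1\Psi=\nabla\Psi+(\zeta\cdot\Psi)Z$, we have
\begin{equation}\label{eq-dY}
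\partial_1Y=\nabla\Psi+\hat\zeta+(\zeta\cdot\Psi)Y,\qquad \partial_2Y=\partial_2\Psi .
\end{equation}
The vector $Y$ is null and $\langle\partial_iY,\partial_jY\rangle=\lambda\rho^{-2}\delta_{ij}$. This gives \eqref{eq-conf}.

Let $D$ denote the value of $\Delta\log\rho$ computed with $Z$ held fixed. From $\Delta\psi=2\lambda(H-\psi)$ we get
\[
D=-\frac{2\lambda}{\rho}\,(z\cdot H-z\cdot\psi)-\frac{\lambda|z^\top|^2}{\rho^2}.
\]
The relation $z_0^2-|z|^2=1$ gives $|z^\top|^2=\rho(\rho+2z\cdot\psi)-1-|z^\perp|^2$. Hence
\begin{equation}\label{eq-point}
\lambda(1+|H|^2)=\frac{\lambda}{\rho^2}+\lambda\Bigl|H-\frac{z^\perp}{\rho}\Bigr|^2-D .
\end{equation}
This is the classical identity behind the M\"obius invariance of $\W$.

To integrate $D$, consider the Lipschitz $1$-form $\alpha=\langle\dd X,Z\rangle/\langle X,Z\rangle$ on $\KB$. Its divergence is
\[
\operatorname{div}\alpha=D+\frac{\langle\partial_1X,\zeta\rangle}{\langle X,Z\rangle}-\frac{\langle\partial_1X,Z\rangle\langle X,\zeta\rangle}{\langle X,Z\rangle^2}
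=D-\Bigl\langle\frac{\partial_1X}{\rho},\,\zeta+(\zeta\cdot\Psi)Z\Bigr\rangle .
\]
The vector $\zeta+(\zeta\cdot\Psi)Z$ is orthogonal to $Y$, and $\partial_1X/\rho\equiv\partial_1Y$ modulo $Y$. So \eqref{eq-dY} yields
\[
\operatorname{div}\alpha=D-\nabla\Psi\cdot\zeta-|\hat\zeta|^2 .
\]
The integral of $\operatorname{div}\alpha$ vanishes, and \eqref{eq-energy} follows from \eqref{eq-point}.

The last assertion follows from
\[
\Delta X=\frac{2\lambda}{\rho}\bigl(Z-z_0X-(0,z^\top)\bigr)+2\lambda\Bigl(0,H-\frac{z^\perp}{\rho}\Bigr),
\]
because $\spn\{X,\partial_1X,\partial_2X\}=\spn\{Y,\partial_1Y,\partial_2Y\}$ and $\Delta Y\equiv\Delta X/\rho$ modulo this space.
\end{proof}

The curves $Z$ will be produced by the following standard lemma (compare \cite{DE,BCG}).

\begin{lemma}\label{lem-buse}
Let $\gamma$ be a horizontal or vertical circle, let $\mathbb E$ be the average over $\gamma$, and let $g>0$ be a smooth function on $\gamma$. Then $f(Z)=\mathbb E[g\log\rho]$ is a smooth function on $\HH$ that tends to $+\infty$ at infinity. Its Hessian is positive definite, and $\operatorname{grad}f=-\mathbb E[g\Psi]$.
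\end{lemma}

\begin{proof}
For a unit vector $e\in T_Z\HH$ we have
\[
f(\exp_Z(re))-f(Z)=\mathbb E\bigl[g\log\bigl(\cosh r-(e\cdot\Psi)\sinh r\bigr)\bigr].
\]
The first and second derivatives at $r=0$ are $-\mathbb E[g\,e\cdot\Psi]$ and $\mathbb E[g(1-(e\cdot\Psi)^2)]$. As $\psi|_\gamma$ has finitely many critical points, $|e\cdot\Psi|<1$ almost everywhere on $\gamma$. Thus the Hessian is positive definite. By dominated convergence, $f(\exp_Z(re))/r\to\mathbb Eg>0$ as $r\to\infty$. A convex function that tends to $+\infty$ along every ray from one point tends to $+\infty$ at infinity.
\end{proof}

For $g=1$, the unique minimum point of $f$ is the \emph{conformal barycentre} of $\psi|_\gamma$. It is characterized by $\mathbb E\Psi=0$, and it depends smoothly on $\gamma$ by the implicit function theorem.

\section{The Willmore energy of $\KB$ for $b\ge b_0$}\label{sec4}

\begin{theorem}\label{thm-large}
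If $b\ge b_0$, then $\W(\psi)\ge\W_0$. Equality holds only if $b=b_0$ and $\psi$ is M\"obius congruent to $\Phi$.
\end{theorem}

We begin with a sharp area estimate on the flat M\"obius band
\[
\mathbb M=\bigl((\R/4\pi\Z)\times[0,\KK]\bigr)\big/\bigl((t,\KK)\sim(t+2\pi,\KK)\bigr),
\]
whose boundary is the circle $s=0$. This band is one half of the domain of $\Phi$.

\begin{lemma}\label{lem-band}
Let $\Psi:\mathbb M\to\sn$ be smooth and weakly conformal, with $\int_0^{4\pi}\Psi(t,0)\,\dd t=0$. Then its area is at least $\W_0/2$. If equality holds, then $\Psi$ is the composition of $\Phi|_{\mathbb M}$ with a linear isometric embedding $\R^5\to\R^{N+1}$.
\end{lemma}

\begin{proof}
Write $\Psi=\sum_{n\in\Z}\varphi_n(s)e^{int/2}$. The hypothesis gives $\varphi_0(0)=0$, and the identification along $s=\KK$ gives $\varphi_n(\KK)=0$ for odd $n$. Put
\[
(f_n,\mu_n)=
\begin{cases}
(\jsn,0),&n=0,\\
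(\jcn,\frac14),&n\text{ odd},\\
(\jdn,1),&n\ne0\text{ even}.
\end{cases}
\]
Then $f_n>0$ on $(0,\KK)$ and $Lf_n=-\mu_nf_n$. At each endpoint either $f_n'=0$ and $f_n>0$, or else $f_n$ has a simple zero and $\varphi_n$ vanishes. Integration by parts therefore produces no boundary terms, and
\[
\int_0^{\KK}\Bigl(|\varphi_n'|^2+\frac{n^2}4|\varphi_n|^2-V|\varphi_n|^2\Bigr)
=\int_0^{\KK}\Bigl(f_n^2\Bigl|\Bigl(\frac{\varphi_n}{f_n}\Bigr)'\Bigr|^2+\Bigl(\frac{n^2}4-\mu_n\Bigr)|\varphi_n|^2\Bigr)\ge0 .
\]
Summing over $n$ and using $|\Psi|=1$ and \eqref{eq-W0}, we obtain
\[
\operatorname{Area}(\Psi)=\frac12\int_{\mathbb M}|\dd\Psi|^2\ge\frac12\int_{\mathbb M}V=2\pi\KK\,\overline V=\frac{\W_0}2 .
\]

If equality holds, then
\[
\Psi=\mathbf a\jsn s+\mathbf b(t)\jcn s+\mathbf c(t)\jdn s,
\]
where $\mathbf b=\operatorname{Re}(\mathbf b_0e^{it/2})$, $\mathbf c=\operatorname{Re}(\mathbf c_0e^{it})$, and $\mathbf a,\mathbf b_0,\mathbf c_0$ are constant. The analytic functions $1$, $\jsn^2$, $\jsn\jcn$, $\jsn\jdn$, $\jcn\jdn$ are linearly independent, as one sees from their behaviour under $s\mapsto-s$ and $s\mapsto s+2\KK$. So $|\Psi|=1$ means that, for all $t$,
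\[
\mathbf a\cdot\mathbf b=\mathbf a\cdot\mathbf c=\mathbf b\cdot\mathbf c=0,\qquad |\mathbf b|^2+|\mathbf c|^2=1,\qquad |\mathbf a|^2=|\mathbf b|^2+\tfrac14|\mathbf c|^2 .
\]
Hence $|\mathbf b|$ and $|\mathbf c|$ are constant. The frequencies $\frac32$ and $\frac12$ in $\mathbf b\cdot\mathbf c=0$ give $\mathbf b_0\cdot\mathbf c_0=\overline{\mathbf b}_0\cdot\mathbf c_0=0$. Thus $\mathbf b$ and $\mathbf c$ are round circles, possibly of radius zero, in planes orthogonal to each other and to $\mathbf a$. Conformality at $s=0$ reads $|\mathbf a|^2=\frac14|\mathbf b|^2+|\mathbf c|^2$. It follows that $|\mathbf b|^2=|\mathbf c|^2=\frac12$ and $|\mathbf a|^2=\frac58$, which is \eqref{eq-Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Put $t=4\pi x\in\R/4\pi\Z$ and $s=4\pi y\in[0,2\pi b]$. Then $\KB$ is this cylinder, with $t$ and $t+2\pi$ identified along each boundary circle. Since $2\pi b\ge2\KK$, it is the union of
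\[
M_1=\{s\le\KK\},\qquad \mathcal C=\{\KK\le s\le2\pi b-\KK\},\qquad M_2=\{s\ge2\pi b-\KK\},
\]
and both $M_i$ are isometric to $\mathbb M$.

On $\mathcal C$, let $Z(s)$ be the conformal barycentre of $\psi(\cdot,s)$. Extend $Z$ continuously by a constant on each $M_i$. We apply Proposition \ref{prop-gauge} with $(x_1,x_2)=(s,t)$.

On $M_i$ we have $\zeta=0$, so the integrand in \eqref{eq-energy} is the area density of $\Psi$. On $\mathcal C$, by \eqref{eq-conf}, the integrand equals
\[
|\nabla\Psi+\hat\zeta|^2-\nabla\Psi\cdot\zeta-|\hat\zeta|^2=|\nabla\Psi|^2+\nabla\Psi\cdot\zeta .
\]
The last term integrates to zero over each horizontal circle, because $\int\Psi\,\dd t=0$ for all $s$ in $\mathcal C$. Therefore
\begin{equation}\label{eq-split}
\W(\psi)=\operatorname{Area}(\Psi|_{M_1})+\operatorname{Area}(\Psi|_{M_2})+\int_{\mathcal C}|\nabla\Psi|^2\,\dd t\,\dd s+\RR .
\end{equation}
Lemma \ref{lem-band} applies to both bands, and $\W(\psi)\ge\W_0$ follows.

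Suppose now that $\W(\psi)=\W_0$. Then both $\Psi|_{M_i}$ are congruent to $\Phi|_{\mathbb M}$, $\nabla\Psi=0$ on $\mathcal C$, and $\RR=0$.

If $b=b_0$, then $Z$ is constant and $\Psi$ is smooth. Matching the values and the normal derivatives of the two halves along their common boundary shows that $\Psi$ is congruent to $\Phi$.

Assume that $b>b_0$, and work in the interior of $\mathcal C$. By \eqref{eq-conf} we have $\Psi_t\cdot\zeta=0$. So $\Psi\cdot\zeta$ is independent of $t$, and it vanishes because its average does. The spaces $F_s=\spn\{\Psi(t,s)\mid t\in\R\}$ are parallel along $Z$. Hence both $\zeta$ and $\nabla\zeta$ are orthogonal to $F_s$. By \eqref{eq-dY},
\[
Y_s=\zeta,\qquad Y_t=\Psi_t,\qquad \Delta Y=\Psi_{tt}+\nabla\zeta+|\zeta|^2Z .
\]
Each curve $\Psi(\cdot,s)$ is a parallel translate of $\Psi(\cdot,\KK)$, and so it is congruent to $(e^{it/2},e^{it})/\sqrt2$. In particular $\lambda>0$, and $\Psi,\Psi_t,\Psi_{tt}$ are linearly independent. On the other hand, projecting the last assertion of Proposition \ref{prop-gauge} orthogonally to $F_s$ gives $\Psi_{tt}\in\spn\{\Psi,\Psi_t\}$. This is a contradiction.
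\end{proof}

\section{The Willmore energy of $\KB$ for $b<b_0$}\label{sec5}

In this range we obtain an explicit gap.

\begin{theorem}\label{thm-small}
If $0<b<b_0$, then
\[
\W(\psi)\ge\W_0+\frac1{10}\Bigl(1-\frac b{b_0}\Bigr)^2 .
\]
\end{theorem}

Set $\beta=b_0/b>1$, $t=4\pi x$ and $s=\KK+4\KK y/b$. The flat metric is a constant multiple of $\beta^2\dd t^2+\dd s^2$. A fundamental domain is $[0,2\pi]\times\R/4\KK\Z$, and
\begin{equation}\label{eq-deck}
\psi(t+2\pi,s)=\psi(t,2\KK-s).
\end{equation}
We write $\Et$ for the average over $t\in[0,2\pi]$ and a prime for $\dd/\dd t$. In this section and in the appendix, $\nabla$ is the covariant derivative with respect to $t$.

\subsection{The choice of the frame}
Fix $\sigma>0$, and let $g(s)$ be one of the two weights
\[
g=1\qquad\text{or}\qquad g=\sqrt{\KK/\EE}\,\jdn .
\]
In both cases $\Es g^2=1$ and $g(2\KK-s)=g(s)$. Once a point $o\in\HH$ is chosen, we identify every $T_Z\HH$ with $T_o\HH\cong\R^{N+1}$ by parallel transport along the geodesic from $o$ to $Z$.

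\begin{lemma}\label{lem-frame}
There are a point $o\in\HH$ and a smooth $2\pi$-periodic curve $Z(t)$ in $\HH$ such that $U(t):=\Es[g\Psi]$ satisfies
\[
Z(t)=\exp_o(\sigma U(t)),\qquad U(\pi)=-U(0).
\]
\end{lemma}

\begin{proof}
Let $f_t$ be the function of Lemma \ref{lem-buse} for the vertical circle at $t$ and the weight $g$. By \eqref{eq-deck}, $f_{t+2\pi}=f_t$. The function
\[
(o,Z_0,Z_\pi)\longmapsto f_0(Z_0)+f_\pi(Z_\pi)+\frac{\operatorname{dist}(o,Z_0)^2+\operatorname{dist}(o,Z_\pi)^2}{2\sigma}
\]
tends to $+\infty$ at infinity in $\HH^3$, so it has a minimum point. At this point $o$ is the midpoint of $Z_0$ and $Z_\pi$.

With this $o$, let $Z(t)$ be the minimum point of $f_t+\operatorname{dist}(o,\cdot)^2/(2\sigma)$. This function has positive definite Hessian. Hence $Z(t)$ is unique, smooth and periodic, and $Z(0)=Z_0$, $Z(\pi)=Z_\pi$. As $\operatorname{grad}f_t=-U$, the critical point equation is $\sigma U=\exp_o^{-1}Z$. The midpoint property then gives $U(\pi)=-U(0)$.
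\end{proof}

We use this curve $Z$ in Proposition \ref{prop-gauge}. Put
\[
u=|U|\le1,\qquad \xi=\frac{Z'}{\sigma},\qquad \ve=\frac{\sigma^2}{(1+\sigma)^2},\qquad k=\frac{\beta}{1+\sigma},
\]
and
\begin{equation}\label{eq-T}
\TT=(1-\ve)\,\Es|\nabla\Psi|^2+\ve\Bigl(2\,\Es[\nabla\Psi]\cdot\xi-|\xi|^2+\Es(\xi\cdot\Psi)^2\Bigr).
\end{equation}

\begin{proposition}\label{prop-reduce}
We have
\begin{equation}\label{eq-reduce}
\frac{k\,\W(\psi)}{4\pi\KK}\ge\Et\bigl[k^2\,\Es|\Psi_s|^2+\TT\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Take $(x_1,x_2)=(\beta t,s)$ and $\theta=1/(2+2\sigma)$. In \eqref{eq-energy}, write $\lambda/\rho^2$ as $\theta$ times its first expression in \eqref{eq-conf} plus $1-\theta$ times the second. With $\hat\xi=\xi-(\xi\cdot\Psi)\Psi$, this gives
\[
\frac{\W(\psi)}{8\pi\KK}\ge\Et\Es\Bigl[\beta\theta|\Psi_s|^2+\frac1\beta\Bigl((1-\theta)|\nabla\Psi|^2+(1-2\theta)\sigma\,\nabla\Psi\cdot\xi-\theta\sigma^2|\hat\xi|^2\Bigr)\Bigr].
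\]
Multiply by $2k$ and use the identities
\[
k=2\theta\beta,\qquad 4\theta(1-\theta)=1-\ve,\qquad 4\theta(1-2\theta)\sigma=2\ve,\qquad 4\theta^2\sigma^2=\ve.\qedhere
\]
\end{proof}

Next we express $\xi$ and $\nabla$ in polar coordinates about $o$. Where $U\ne0$, write $U=u\omega$ with $|\omega|=1$, and set
\[
v=u|\omega'|,\qquad C=\cosh(\sigma u),\qquad S=\frac{\sinh(\sigma u)}{\sigma u}\in[1,C].
\]
Taking $o=(1,0)$, we have $Z=(\cosh\sigma u,\ \omega\sinh\sigma u)$. Our identification sends the radial vector $(\sinh\sigma u,\ \omega\cosh\sigma u)$ to $\omega$, and it sends $(0,e)$ to $e$ whenever $e\perp\omega$. Differentiating, we find $\nabla e=e'+\Omega e$ for every vector field $e$ along $Z$, where
\begin{equation}\label{eq-Omega}
\Omega e=(C-1)\bigl((e\cdot\omega)\omega'-(e\cdot\omega')\omega\bigr),\qquad |\Omega e|\le\frac{(C-1)v}{u}\,|e| .
\end{equation}
Note that $\Omega$ is skew-symmetric. Moreover,
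\begin{equation}\label{eq-polar}
\xi=u'\omega+Su\omega',\qquad \nabla U=u'\omega+Cu\omega' .
\end{equation}
Since $\Es g^2=1$, the Cauchy--Schwarz inequality gives $\Es(\xi\cdot\Psi)^2\ge(\xi\cdot U)^2=u^2u'^2$. Together with \eqref{eq-polar}, this yields
\begin{multline}\label{eq-mean}
(1-\ve)|\nabla U|^2+\ve\bigl(2\nabla U\cdot\xi-|\xi|^2+\Es(\xi\cdot\Psi)^2\bigr)\\
\ge(1+\ve u^2)u'^2+\bigl(C^2-\ve(C-S)^2\bigr)v^2 .
\end{multline}

For constants $A>0$ and $B\ge0$, consider the smooth closed curve
\[
\Gamma_{A,B}=\sqrt{A+Bu^2}\;U .
\]
Since $(A+2Bu^2)^2=(A+Bu^2)(A+3Bu^2)+B^2u^4$ and $u\le1$, we have
\begin{equation}\label{eq-Gamma}
|\Gamma_{A,B}'|^2\le\Bigl(A+\Bigl(3B+\frac{B^2}A\Bigr)u^2\Bigr)u'^2+(A+Bu^2)v^2 .
\end{equation}
By Lemma \ref{lem-frame}, inequality \eqref{eq-wirt} applies to $\Gamma_{A,B}$ on $[0,\pi]$ and on $[\pi,2\pi]$. Hence
\begin{equation}\label{eq-GammaW}
\Et|\Gamma_{A,B}'|^2\ge\Et[Au^2+Bu^4].
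\end{equation}

The lower bounds for $\TT$ below compare continuous functions of $t$. They are immediate on any interval where $U\equiv0$, since there $\xi=0$ and $\Omega=0$. It therefore suffices to prove them where $U\ne0$.

\subsection{The case $b\le b_0/2$}

\begin{proposition}\label{prop-far}
If $\beta\ge2$, then $\W(\psi)\ge\frac{575}{576}\cdot4\pi\KK\approx6.731\pi$.
\end{proposition}

\begin{proof}
Take $g=1$ and $\sigma=\frac56\beta-1\ge\frac23$, so that $k=\frac65$. Write $\Psi=U+Q$ with $\Es Q=0$. Then
\[
\Es[\nabla\Psi]=\nabla U,\qquad \Es|\nabla\Psi|^2=|\nabla U|^2+\Es|\nabla Q|^2 .
\]
Differentiating $\Es|Q|^2=1-u^2$ gives $\Es[Q\cdot\nabla Q]=-uu'$, so $\Es|\nabla Q|^2\ge u^2u'^2$. Also
\[
C^2-\ve(C-S)^2\ge C^2-(C-1)^2=2C-1\ge1+\sigma^2u^2 .
\]
Thus \eqref{eq-T} and \eqref{eq-mean} give
\begin{equation}\label{eq-Tfar}
\TT\ge(1+u^2)u'^2+(1+\sigma^2u^2)v^2 .
\end{equation}
As $\sigma^2>0.3$, it follows from \eqref{eq-Gamma} that $\TT\ge|\Gamma_{1,\,0.3}'|^2$.

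Wirtinger's inequality on $\R/4\KK\Z$ gives $\Es|\Psi_s|^2\ge\kappa^2(1-u^2)$, and $k^2\kappa^2>\frac54$ by \eqref{eq-num}. Hence \eqref{eq-reduce} and \eqref{eq-GammaW} yield
\[
\frac65\cdot\frac{\W(\psi)}{4\pi\KK}\ge\Et\Bigl[\frac54(1-u^2)+u^2+\frac3{10}u^4\Bigr]\ge\frac54-\frac5{96}=\frac{115}{96}.\qedhere
\]
\end{proof}

\subsection{The case $b_0/2\le b<b_0$}
Here the estimate has to become sharp as $b\to b_0$. For this we use the weight $\jdn$, together with the fact that the gluing \eqref{eq-deck} reverses the vertical circles.

Take $g=\sqrt{\KK/\EE}\,\jdn$, and choose $\sigma$ by the equation
\begin{equation}\label{eq-sigma}
\beta=(1+\sigma)\Bigl(1+\frac\ve2\Bigr),\qquad\text{that is,}\qquad k=1+\frac\ve2 .
\end{equation}
The expression $(1+\sigma)(1+\ve/2)$ equals $1$ at $\sigma=0$ and exceeds $2$ at $\sigma=\frac56$. So for $1<\beta\le2$ there is a solution with
\[
0<\sigma<\tfrac56,\qquad 0<\ve<0.21 .
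\]
Let $g_1=\jcn/(\Es\jcn^2)^{1/2}$, and define
\[
P=\Es[g_1\Psi],\qquad h=\sqrt{1-\ve(1-u^2)},\qquad G=hP .
\]
By \eqref{eq-deck} we have $G(t+2\pi)=-G(t)$. So \eqref{eq-wirt} gives
\begin{equation}\label{eq-GW}
\Et|G'|^2\ge\tfrac14\,\Et\bigl[h^2|P|^2\bigr].
\end{equation}

The next two lemmas estimate the two terms in \eqref{eq-reduce}. They are proved in Appendix \ref{app}.

\begin{lemma}\label{lem-loop}
For every $t$,
\begin{align}
\Es|\Psi_s|^2&\ge\overline V-u^2-\tfrac14|P|^2,\label{eq-loop1}\\
\Es|\Psi_s|^2&\ge\overline V-u^2-\tfrac18(1-u^2).\label{eq-loop2}
\end{align}
\end{lemma}

\begin{lemma}\label{lem-time}
With $A=1-0.005\,\ve$ and $B=0.7\,\ve$, we have
\[
\TT\ge|\Gamma_{A,B}'|^2+(1-\ve)|G'|^2 .
\]
\end{lemma}

\begin{proposition}\label{prop-near}
If $1<\beta\le2$, then $\W(\psi)\ge\W_0+4\pi\KK\cdot0.008\,\ve/k$.
\end{proposition}

\begin{proof}
By \eqref{eq-reduce}, Lemma \ref{lem-time}, \eqref{eq-GammaW} and \eqref{eq-GW},
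\[
\frac{k\,\W(\psi)}{4\pi\KK}\ge\Et\Bigl[k^2\,\Es|\Psi_s|^2+\frac{1-\ve}4h^2|P|^2+Au^2+Bu^4\Bigr].
\]
At each $t$, multiply \eqref{eq-loop1} by $(1-\ve)h^2$ and \eqref{eq-loop2} by
\[
k^2-(1-\ve)h^2=\ve\Bigl(3-\frac{3\ve}4-(1-\ve)u^2\Bigr)>0,
\]
and add the results. The terms in $|P|^2$ cancel, so the integrand is at least
\[
k^2(\overline V-u^2)-\frac\ve8\Bigl(3-\frac{3\ve}4-(1-\ve)u^2\Bigr)(1-u^2)+Au^2+Bu^4 .
\]
With $k=1+\ve/2$, this equals $k\overline V+\ve(F_0+\ve F_1)$, where
\begin{align*}
F_0&=\frac{\overline V}2-\frac38-0.505\,u^2+0.575\,u^4,\\
F_1&=\frac{\overline V-u^2}4+\frac18\Bigl(\frac34-u^2\Bigr)(1-u^2).
\end{align*}
Since $\overline V>0.991$ and $0\le u\le1$, we have
\[
F_0>0.1205-\frac{0.505^2}{2.3}>0.0096,\qquad F_1>-\frac{0.009}4-\frac1{512}>-0.0043 .
\]
Hence $F_0+\ve F_1>0.008$, and the proposition follows from \eqref{eq-W0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
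Note that $4\pi\KK>21$. If $\beta\ge2$, then Proposition \ref{prop-far} and \eqref{eq-num} give
\[
\W(\psi)-\W_0>21\Bigl(\frac{575}{576}-0.9911\Bigr)>\frac1{10}.
\]
If $1<\beta\le2$, then $1/(1+\sigma)=1-\sqrt\ve$ and \eqref{eq-sigma} give $1-1/\beta=\sqrt\ve\,(1+\sqrt\ve/2)/k$. By the Cauchy--Schwarz inequality, $(1+\sqrt\ve/2)^2\le\frac32k$. Therefore $\ve/k\ge\frac23(1-1/\beta)^2$. Since $21\cdot0.008\cdot\frac23>\frac1{10}$, Proposition \ref{prop-near} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Combine Theorems \ref{thm-large} and \ref{thm-small} with \eqref{eq-W0}.
\end{proof}

\begin{remark}
The method also gives a short proof of the inequality of Ni and Wang \cite{NW2} for tori. Let $\psi$ be a conformal immersion of $\R^2/2\pi(\Z(1,0)+\Z(a,\beta))$ with $\beta>1$. Average over the circles of length $2\pi$ in the direction $(1,0)$, and take $g=1$ and $\sigma=\beta-1$, so that $k=1$. Lemma \ref{lem-frame}, Proposition \ref{prop-reduce} and \eqref{eq-Tfar} hold with $4\KK$ replaced by $2\pi$. Therefore
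\[
\W(\psi)\ge2\pi^2\,\Et\bigl[1-u^2+|U'|^2\bigr]\ge2\pi^2 .
\]
The remaining conformal classes were treated by Li and Yau \cite{LY}.
\end{remark}

\appendix
\section{Auxiliary lemmas in Section \ref{sec5}}\label{app}

Throughout, $g=\sqrt{\KK/\EE}\,\jdn$. We set $\bar g=\Es g$ and $\delta=\sqrt{1-\bar g^2}$. Since $\bar g^2=\kappa^2\KK/\EE$, the bounds \eqref{eq-num} give
\begin{equation}\label{eq-delta}
\delta^2<0.0026,\qquad 0.9986<\bar g<1 .
\end{equation}

\subsection{Proof of Lemma \ref{lem-loop}}
On $\R/4\KK\Z$ the function $\jdn$ has no zeros, while $\jcn$ and $\jsn$ have two zeros each. By the oscillation theorem for periodic Sturm--Liouville problems \cite[Chapter 8, Theorem 3.1]{CL}, they are the first three eigenfunctions of $L$. By \eqref{eq-lame}, the only negative eigenvalues of $L$ are therefore $-1$ and $-\frac14$, with normalized eigenfunctions $g$ and $g_1$. Hence
\[
\Es\bigl[|\Psi_s|^2-V|\Psi|^2\bigr]\ge-u^2-\tfrac14|P|^2,
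\]
which is \eqref{eq-loop1} because $|\Psi|=1$.

For \eqref{eq-loop2}, let $m=|\Es\Psi|$, and let $n$ be the root mean square of the part of $\Psi$ with frequencies at least $2\kappa$. Parseval's identity gives
\[
\Es|\Psi_s|^2\ge\kappa^2(1-m^2+3n^2).
\]
The function $g-\bar g$ has mean zero, period $2\KK$ and root mean square $\delta$. Thus $\bar gm\le u+\delta n$. Put $\mu=1-\frac43\delta^2>0.9965$. Then
\[
\bar g^2m^2\le\Bigl(\mu+\frac{\delta^2}3\Bigr)\Bigl(\frac{u^2}\mu+3n^2\Bigr)=\bar g^2\Bigl(\frac{u^2}\mu+3n^2\Bigr),
\]
and so $\Es|\Psi_s|^2\ge\kappa^2-\kappa^2u^2/\mu$. By \eqref{eq-num} we have $\kappa^2>\overline V-\frac18$ and $\kappa^2/\mu<\frac78$. This proves \eqref{eq-loop2}.\qed

\subsection{Proof of Lemma \ref{lem-time}}
Write $\Psi=gU+g_1P+Q$, so that $\Es[gQ]=\Es[g_1Q]=0$. Put
\[
p=|P|,\qquad q=(\Es|Q|^2)^{1/2},\qquad \eta=(\Es|\nabla Q|^2)^{1/2}.
\]
Then $u^2+p^2+q^2=1$, and
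\begin{equation}\label{eq-A0}
\Es|\nabla\Psi|^2=|\nabla U|^2+|\nabla P|^2+\eta^2,\qquad P\cdot\nabla P=-uu'-\Es[Q\cdot\nabla Q].
\end{equation}
Note also that $u\le\bar g<1$, so $h<1$.

\smallskip
\noindent{\bf Step 1. The derivative of $G$.}
We have $G'=h\nabla P+h'P-h\Omega P$ and $P\cdot\Omega P=0$. Hence
\[
|G'|^2=h^2|\nabla P-\Omega P|^2+2hh'\,P\cdot\nabla P+h'^2p^2 .
\]
We use Young's inequality, \eqref{eq-Omega} and $1-h^2=\ve(1-u^2)\ge\ve p^2$ to get
\[
h^2|\nabla P-\Omega P|^2\le|\nabla P|^2+\frac{h^2}{1-h^2}|\Omega P|^2\le|\nabla P|^2+\frac{(C-1)^2}{\ve u^2}v^2 .
\]
Since $hh'=\ve uu'$ and $h^2\ge\frac12$, it follows from \eqref{eq-A0} that
\begin{align*}
2hh'\,P\cdot\nabla P+h'^2p^2&\le-2\ve u^2u'^2+2\ve u|u'|q\eta+2\ve^2u^2u'^2p^2\\
&\le-2\ve u^2u'^2+\tfrac12\eta^2+2\ve^2u^2u'^2(p^2+q^2).
\end{align*}
Combining these estimates and using $p^2+q^2\le1$, we obtain
\begin{equation}\label{eq-A1}
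|\nabla P|^2+\tfrac12\eta^2\ge|G'|^2+2\ve(1-\ve)u^2u'^2-\frac{(C-1)^2}{\ve u^2}v^2 .
\end{equation}

\smallskip
\noindent{\bf Step 2. The mixed term in $\TT$.}
As $\Es g_1=0$, we have $\Es[\nabla\Psi]=\bar g\nabla U+\Es[\nabla Q]$. Moreover,
\[
|\Es[\nabla Q]|=\bigl|\Es[(1-\bar gg)\nabla Q]\bigr|\le\delta\eta,
\]
and $|\xi|\le|\nabla U|$ by \eqref{eq-polar}. Thus Young's inequality gives
\[
2\ve\,\Es[\nabla\Psi]\cdot\xi\ge2\ve\,\nabla U\cdot\xi-\frac{1-\ve}2\eta^2-\ve\Bigl(2(1-\bar g)+\frac{2\ve\delta^2}{1-\ve}\Bigr)|\nabla U|^2 .
\]
By \eqref{eq-delta} and $\ve<0.21$, the expression in parentheses is less than $\nu:=0.005$. We insert this inequality, \eqref{eq-A0}, \eqref{eq-A1} and \eqref{eq-mean} into \eqref{eq-T}. Recalling that $A=1-\nu\ve$, we arrive at
\begin{equation}\label{eq-A2}
\TT\ge(1-\ve)|G'|^2+c_1u'^2+c_2v^2,
\end{equation}
where
\[
c_1=A+\ve\bigl(1+2(1-\ve)^2\bigr)u^2,\qquad c_2=AC^2-\ve(C-S)^2-\frac{1-\ve}{\ve u^2}(C-1)^2 .
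\]

\smallskip
\noindent{\bf Step 3. The coefficients $c_1$ and $c_2$.}
For $\ve<0.21$ we have
\[
\ve\bigl(1+2(1-\ve)^2\bigr)>2.24\,\ve>\ve\Bigl(2.1+\frac{0.49\,\ve}A\Bigr)=3B+\frac{B^2}A .
\]
Hence $c_1\ge A+(3B+B^2/A)u^2$.

To estimate $c_2$, put $d=\sigma u\le\sigma$. Then
\[
C^2=1+\sinh^2d,\qquad 0\le C-S\le C-1\le\frac d2\sinh d,\qquad \frac{1-\ve}{\ve u^2}=\frac{1+2\sigma}{d^2}.
\]
Consequently $c_2\ge A+c_3\sinh^2d$, where
\[
c_3=\frac{3-2\sigma}4-\nu\ve-\frac{\ve\sigma^2}4 .
\]
For $0<\sigma<\frac56$,
\[
(1+\sigma)^2c_3=\frac34+\sigma\Bigl(1-\frac\sigma4-\nu\sigma-\frac{\sigma^2}2-\frac{\sigma^3}4\Bigr)\ge\frac34 .
\]
Since $\sinh^2d\ge\sigma^2u^2=\ve(1+\sigma)^2u^2$, we conclude that $c_2\ge A+\frac34\ve u^2\ge A+Bu^2$.

The lemma now follows from \eqref{eq-A2} and \eqref{eq-Gamma}.\qed

\end{document}
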